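# The square of the Thue–Morse constant is normal

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Thue–Morse constant $\tau=0.0110100110010110\ldots$ (in binary) is a classical deterministic number. We prove that $\tau^2$ is normal in base 2. More generally, $P(\tau)$ is normal for every rational polynomial $P$ of degree at least two, and the analogous statement holds in every base. We deduce this from Rauzy's theorem and a new normality criterion for the numbers $\sum c(n)r^{-n}$, where $c$ is an integer-valued regular sequence with a strongly irreducible matrix representation. The criterion also applies to Stern's diatomic sequence. The proof views the digit statistics as the distribution of a random walk on a torus driven by non-invertible endomorphisms, and combines an entropy estimate with an $r$-adic equidistribution theorem.

## 1. Introduction

Let $r\ge2$ be an integer. A real number is *normal in base $r$* if every block of $j$ digits has frequency $r^{-j}$ in its base $r$ expansion. It is *deterministic in base $r$* if every limit of the empirical measures of that expansion has entropy zero under the shift. We denote these two classes by $\mathcal N(r)$ and $\mathcal D(r)$.

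The effect of linear operations on these classes is well understood. Nonzero rational multiples of normal numbers are normal (Wall [Wa]), and the translations that preserve normality are exactly those by deterministic numbers (Rauzy [Ra]). Bergelson and Downarowicz [BD] explained both facts through entropy and showed that multiplication behaves differently. They constructed two deterministic numbers with a normal product, and deduced that some deterministic number has a non-deterministic square.

Multiplication is also known to create normality from random digits. A typical point of the middle-third Cantor set becomes normal in base 3 when it is squared (Hochman and Shmerkin [HS]) or multiplied by a fixed irrational number (Dayan, Ganguly and Weiss [DGW]). Manai studied polynomial images of numbers with random digits [Ma1], and showed that normality preserving $C^2$ maps are affine [Ma2].

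In these results the number is chosen at random or built for the purpose. They do not say what multiplication does to a deterministic number that is given in advance. The standard example is the *Thue–Morse constant*
$$\tau_r=\sum_{n\ge0}\frac{t_n}{r^{n+1}},$$
where $t_n\in\{0,1\}$ is the parity of the number of 1's in the binary expansion of $n$. Its digits are generated by a two-state automaton. Our first theorem determines the digit statistics of every element of the ring $\mathbb Q[\tau_r]$.

**Theorem 1.1.** *Let $r\ge2$ and $P\in\mathbb Q[X]$. The number $P(\tau_r)$ is deterministic in base $r$ if $\deg P\le1$, and normal in base $r$ if $\deg P\ge2$. In particular, the square of $\tau_2=0.412454\ldots$ is normal in base 2.*

It follows that the powers $\tau_r^2,\tau_r^3,\dots$ are $r$-independent in the sense of [BD].

Theorem 1.1 comes from a general criterion. Let $k\ge2$. An integer sequence $(c(n))_{n\ge0}$ is *$k$-regular* [AS] if there are integer $d\times d$ matrices $A_0,\dots,A_{k-1}$, an integer row vector $u$, and integer column vectors $V(n)$ such that
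$$V(kn+a)=A_aV(n),\qquad c(n)=uV(n)\qquad(n\ge0,\ 0\le a<k).\tag{1.1}$$

**Definition 1.2.** The family $A_0,\dots,A_{k-1}$ is *admissible* if $d\ge2$ and

- (A1) every $A_a$ has nonzero determinant;
- (A2) no finite union of proper nonzero subspaces of $\mathbb C^d$ is mapped into itself by all the $A_a$;
- (A3) no product of the $A_a$ vanishes modulo a prime.

A sequence given by (1.1) with an admissible family is *admissible of rank $d$*.

**Theorem 1.3.** *Let $r\ge2$, and let $c_1,\dots,c_N$ be admissible $k$-regular sequences of pairwise different ranks. Suppose that each of the numbers $x_i=\sum_{n\ge0}c_i(n)r^{-n}$ is irrational. Then $(r^nx_1,\dots,r^nx_N)_{n\ge0}$ is uniformly distributed modulo 1. In particular, each $x_i$ is normal in base $r$.*

No relation between $k$ and $r$ is assumed. For example, the theorem shows that $\sum s(n)r^{-n}$ is normal in base $r$, where $s$ is Stern's diatomic sequence (Corollary 7.2).

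Lehr, Shallit and Tromp [LST] showed that automatic real numbers are not closed under multiplication. The explicit normal numbers closest in form to ours are those of Stoneham [St] and of Bailey and Crandall [BC], such as $\sum 3^{-n}2^{-3^n}$, whose normality comes from the growing denominators of the coefficients. To our knowledge, normality had not been proved for any sum $\sum c(n)r^{-n}$ with $c$ an integer-valued regular sequence.

Our proof reads the base $k$ digits of a position $n$ as the steps of a random walk on a torus. Equidistribution of such walks is the subject of the work of Bourgain, Furman, Lindenstrauss and Mozes [BFLM], Benoist and Quint [BQ], and He and de Saxcé [HdS]. We do not use their theorems, because the Thue–Morse matrices are not invertible over $\mathbb Z$ and our starting distributions vary with the length of the walk. Instead we use the fact that our limit measures are also invariant under multiplication by $r$. Two ideas are borrowed: a drift inequality in the style of Eskin and Margulis [EM], and Host's use of conditional measures on the fibers of multiplication by $r^t$ [Ho].

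The paper is organized as follows. Section 2 collects notation and two facts about random matrix products. In Section 3 we pass from digits to the random walk. Section 4 shows that every invariant part of a limit measure has positive entropy, and Section 5 proves the $r$-adic equidistribution theorem. These are combined in Section 6 to prove Theorem 1.3. Section 7 contains the proof of Theorem 1.1, the application to Stern's sequence, and some open problems.

## 2. Background material

Points of $\mathbb R^d$ and $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ are rows, and frequencies $v\in\mathbb Z^d$ are columns. We write $e(t)=e^{2\pi it}$ and $\hat\nu(v)=\int e(zv)\,d\nu(z)$. The maximum norm is $|\cdot|$, its $p$-adic counterpart is $|\cdot|_p$, and $\|z\|$ is the distance from $z$ to $\mathbb Z^d$. The base $r$ is fixed, $R$ is the map $z\mapsto rz$ on a torus, and $h(\nu)$ is the entropy of an $R$-invariant probability measure. Logarithms without a subscript are natural.

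We use two known theorems.

**Theorem 2.1** (Wall [Wa], Rauzy [Ra]; see also [BD, Section 4]). *The set $\mathcal D(r)$ is a vector space over $\mathbb Q$ containing $\mathbb Q$. If $x\in\mathcal N(r)$, $y\in\mathcal D(r)$ and $q\in\mathbb Q\setminus\{0\}$, then $qx+y\in\mathcal N(r)$.*

**Theorem 2.2** (Bell, Bugeaud and Coons [BBC]). *If $c$ is an integer-valued $k$-regular sequence, then $x=\sum c(n)r^{-n}$ is not a Liouville number. Thus, if $x$ is irrational, there is $C_0$ such that $\|qx\|\ge(2q)^{-C_0}$ for all $q\ge1$.*

For $s=s_0+s_1k+\dots+s_{m-1}k^{m-1}$ with digits $0\le s_i<k$, put $\Pi_m(s)=A_{s_0}A_{s_1}\cdots A_{s_{m-1}}$. Then, for $0\le s<k^m$,
$$V(k^mM+s)=\Pi_m(s)V(M),\qquad \Pi_{m+n}(s+k^mt)=\Pi_m(s)\Pi_n(t).\tag{2.1}$$
We write $\Pi_n=A_{a_1}\cdots A_{a_n}$ for the random product with independent uniform letters $a_i$. Fix $K\ge2$ with $|yA_a|\le K|y|$ for all $y$ and $a$. For a nonsingular family, fix an integer $\Delta\ge2$ divisible by every $\det A_a$.

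Suppose that the family is admissible, and let $H$ be the Zariski closure of the semigroup it generates. This is an algebraic group, and (A2) says that its identity component $H^\circ$ acts irreducibly. Hence $H^\circ$ is reductive with scalar center, and the connected group $[H^\circ,H^\circ]$ also acts irreducibly. By Burnside's theorem, the family is irreducible over every field of characteristic zero. The transposed family is admissible too.

**Lemma 2.3.** *For an admissible family and every sufficiently small $\kappa>0$,*
$$\sup_{y\in\mathbb R^d,\ |y|=1}\mathbb E\,|y\Pi_n|^{-2\kappa}\longrightarrow0\qquad(n\to\infty).$$

*Proof.* The top Lyapunov exponent $\lambda$ is positive. Indeed, if some $|\det A_a|\ge2$, then $d\lambda\ge\mathbb E\log|\det\Pi_1|>0$. Otherwise the matrices generate an infinite, hence unbounded, strongly irreducible subgroup of $GL_d(\mathbb Z)$, and Furstenberg's theorem [Fu] applies.

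By irreducibility, $\frac1n\mathbb E\log|y\Pi_n|\to\lambda$ uniformly on the unit sphere ([FK]; see [BL, Chapter III]). Choose $n_1$ such that $\mathbb E\log|y\Pi_{n_1}|\ge1$ for all unit vectors $y$. These logarithms are uniformly bounded, so $\mathbb E|y\Pi_{n_1}|^{-2\kappa}\le1-\kappa$ for small $\kappa$. Now iterate. ∎

**Lemma 2.4.** *For an admissible family and a prime $p$ there are $\alpha>0$ and $C$ such that, for all nonzero $y\in\mathbb Q_p^d$ and all $n,j\ge0$,*
$$\mathbb P\big(|y\Pi_n|_p\le p^{-j}|y|_p\big)\le Ce^{-\alpha j}.$$
*The same holds for $\Pi_nv$, where $v$ is a nonzero column.*

*Proof.* The sequence $|y\Pi_n|_p$ is nonincreasing. Let $f_j(y)$ be the probability that it reaches a value at most $p^{-j}|y|_p$. The functions $f_j$ are locally constant on the compact projective space. They decrease to the upper semicontinuous function $f(y)=\mathbb P(y\Pi_n\to0)$.

Suppose that $f(y)>0$ for some $y$. By Lévy's zero–one law, $f(y\Pi_n)\to1$ with positive probability. By semicontinuity, $f$ attains the value 1. The set $\{f=1\}\cup\{0\}$ is a linear subspace invariant under every $A_a$, so it equals $\mathbb Q_p^d$. Then $\Pi_n\to0$ almost surely, contrary to (A3).

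Thus $f\equiv0$, and Dini's theorem gives $j_0$ with $f_{j_0}\le\frac12$ everywhere. One step decreases the norm by a bounded factor, so the strong Markov property gives the exponential bound. For columns, transpose. ∎

## 3. Passing from digits to a random walk on the torus

In this section (1.1) is any representation, admissible or not, and $x=\sum c(n)r^{-n}$. Define
$$\xi_m=\sum_{0\le j<k^m}r^{-j}\,u\,\Pi_m(j)\in\mathbb R^d,\qquad \nu_m=\frac1{k^m}\sum_{0\le s<k^m}\delta_{r^s\xi_m\bmod1}.$$
These depend on $u$ and the matrices, but not on $V$. Let $\mathcal P\nu$ be the law of $z\Pi_1$ when $z\in\mathbb T^d$ has law $\nu$ and is independent of $\Pi_1$. We extend $\mathcal P$ linearly to finite measures. It commutes with $R$.

**Lemma 3.1.** *For $0\le s<k^m$, $0\le t<k^n$ and $M\ge0$ we have, modulo 1,*
$$r^{s+k^mt}\,\xi_{m+n}=r^s\xi_m\Pi_n(t)+O\big(K^{m+n}r^{s-k^m}\big),\tag{3.1}$$
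$$r^{s+k^mM}x=r^s\xi_mV(M)+O_M\big(K^mr^{s-k^m}\big).\tag{3.2}$$

*Proof.* Split the sum defining $\xi_{m+n}$ into three parts. After multiplication by $r^{s+k^mt}$, the terms with $j<k^mt$ are integer vectors. By (2.1), those with $k^mt\le j<k^m(t+1)$ give $r^s\xi_m\Pi_n(t)$. The remaining terms are bounded by a geometric series. The proof of (3.2) is the same, using that $|V(M)|$ grows at most polynomially. ∎

By (3.1),
$$\nu_{m+n}-\mathcal P^n\nu_m\to0\ \text{ weakly}^*\quad\text{whenever } m\to\infty \text{ and } n=o(k^m).\tag{3.3}$$

**Lemma 3.2.** *If $\hat\nu_m(V(M))\to0$ for every $M\ge0$, then $\frac1T\sum_{n<T}e(r^nx)\to0$.*

*Proof.* By (3.2), for each fixed $M$ the sum of $e(r^nx)$ over $k^mM\le n<k^m(M+1)$ is $o(k^m)$. Fix $j$, and choose $m$ with $k^{m+j}\le T<k^{m+j+1}$. Then $[0,T)$ consists of such intervals, with $M<k^{j+1}$, and a remainder of length at most $k^{-j}T$. Let $T\to\infty$ and then $j\to\infty$. ∎

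**Definition 3.3.** A *backward orbit* is a sequence $(\sigma^{(n)})_{n\ge0}$ of finite nonnegative $R$-invariant measures on $\mathbb T^d$ such that $\sigma^{(n)}=\mathcal P\sigma^{(n+1)}$ for all $n$.

All terms of a backward orbit have the same mass.

**Lemma 3.4.** *Every limit point of $(\nu_m)$ is the term $\nu^{(0)}$ of a backward orbit.*

*Proof.* Refine the given subsequence so that $\nu_{m-n}$ converges for every $n$, and call the limit $\nu^{(n)}$. It is $R$-invariant because it is a limit of averages along orbit segments of growing length. Now apply (3.3). ∎

## 4. Limit measures have positive entropy

Throughout this section $c$ is admissible and $x$ is irrational. We show that the points $r^s\xi_m$ are weakly separated, and that the random walk turns this into a power bound at every fixed scale.

**Lemma 4.1.** *There is $C$ such that $\|q\,r^s\xi_m\|\ge r^{-CL}$ for all integers $L\ge m\ge1$, $1\le q\le r^L$ and $0\le s\le k^m-CL$.*

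*Proof.* Let $C\ge4$ be large, and suppose that the inequality fails. Let $k^l$ be the largest power of $k$ not exceeding $CL/4$, and let $t=\lceil s/k^l\rceil$. Then $l<m$, $t<k^{m-l}$, and
$$\|q\,r^{k^lt}\xi_m\|\le r^{k^l-CL}\le r^{-k^l}.$$
With $A=\Pi_{m-l}(t)$, formula (3.1) gives $\|q\,\xi_lA\|=O(qK^mr^{-k^l})$.

Multiply on the right by the integer column $\operatorname{adj}(A)V(0)$, whose norm is $O(K^{dm})$, and use (3.2) with $s=M=0$. For $q'=q|\det A|$ we obtain $1\le q'\le(rK^d)^L$ and
$$\|q'x\|=O\big((rK^{d+1})^L\,r^{-CL/(4k)}\big).$$
For large $C$ this contradicts Theorem 2.2. ∎

The walk can bring a point close to $0$ by annihilating a nearby rational point whose denominator divides a power of $\Delta$. The weighted sum in the next lemma accounts for this.

**Lemma 4.2.** *There is $\beta>0$ with the following property. For every sufficiently small $\kappa>0$ there are $n_0$ and $K_1$ such that, for all $z\in\mathbb T^d$ and all multiples $n$ of $n_0$,*
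$$\mathbb E\,\|z\Pi_n\|^{-\kappa}\le K_1+2^{-n/n_0}\,\Phi_n(z),\qquad\text{where}\quad\Phi_n(z)=\sum_{i=0}^ne^{-\beta i}\|\Delta^iz\|^{-\kappa}.$$

*Proof.* Let $\theta\in\mathbb Z[1/\Delta]^d$, and let $j\ge0$ be minimal with $\Delta^j\theta\in\mathbb Z^d$. If $j\ge1$, then $|\theta|_p\ge p^j$ for some prime $p\mid\Delta$. By Lemma 2.4 there are $\beta>0$ and $C'$, independent of $\theta$ and $n$, such that
$$\mathbb P(\theta\Pi_n\in\mathbb Z^d)\le C'^2e^{-6\beta j}.\tag{4.1}$$

Let $\kappa\le\beta/\log\Delta$ be small enough for Lemma 2.3, and put
$$\varepsilon(n)=\sup_{|y|=1}\big(\mathbb E|y\Pi_n|^{-2\kappa}\big)^{1/2}.$$
Choose $n_0$ so that $C'\varepsilon(n_0)\sum_{j\ge0}e^{-\beta j}\le\frac12$.

Write $z=\theta+y$, where $\theta\in\Delta^{-n_0}\mathbb Z^d$ and $|y|$ is minimal, and let $j\le n_0$ be associated with $\theta$ as above. For every product $A$ of length $n_0$, the matrix $\Delta^{n_0}A^{-1}$ is integral. Hence there is $\delta_0>0$, independent of $z$ and $A$, such that
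$$\|zA\|<\delta_0\quad\Longrightarrow\quad\theta A\in\mathbb Z^d\ \text{ and }\ \|zA\|=|yA|.$$
To see this, write $zA$ as an integer vector plus a vector of norm less than $\delta_0$, and multiply by $A^{-1}$.

We also have $\|\Delta^jz\|\le\Delta^j|y|$. The Cauchy–Schwarz inequality and (4.1) now give
$$\mathbb E\|z\Pi_{n_0}\|^{-\kappa}\le\delta_0^{-\kappa}+C'e^{-3\beta j}\varepsilon(n_0)|y|^{-\kappa}\le\delta_0^{-\kappa}+C'\varepsilon(n_0)\sum_{j'=0}^{n_0}e^{-2\beta j'}\|\Delta^{j'}z\|^{-\kappa}.$$
Apply this to $\Delta^iz$, multiply by $e^{-\beta i}$, and sum over $0\le i\le I$. The result is
$$\mathbb E\,\Phi_I(z\Pi_{n_0})\le K'+\tfrac12\Phi_{I+n_0}(z),$$
with $K'$ independent of $I$ and $z$. Iterating from $I=0$ proves the lemma with $K_1=2K'$. ∎

**Proposition 4.3.** *Let $\nu$ be a limit point of $(\nu_m)$. Every $R$-invariant probability measure bounded by a constant multiple of $\nu$ has positive entropy.*

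*Proof.* *Step 1: most pairs of points are separated.* Let $l,n\to\infty$ with $l=O(\log n)$ and $k^l\ge n^2$. For $0\le s,s'<k^l$ put $z(s,s')=(r^s-r^{s'})\xi_l$. We claim that, for a constant $C_1$ depending only on the representation and on $r$, all but a proportion $o(1)$ of the pairs $(s,s')$ satisfy
$$\|\Delta^iz(s,s')\|\ge e^{-C_1(i+\sqrt n)}\qquad(0\le i\le n).\tag{4.2}$$

Let $I$ be the set of integers $2^j\lceil\sqrt n\rceil$, $j\ge0$, that do not exceed $2n$. Fix $s$ and $i\in I$, and put $L=\lceil i\log_r\Delta\rceil$, so that $L\ge l$ for large $n$. With $C$ from Lemma 4.1, call $s'$ *close* if
$$\|\Delta^iz(s,s')\|<\tfrac12r^{-2CL}.$$
If $s'<s''\le k^l-2CL$ are both close, then $s''-s'>L$. Otherwise $q=\Delta^i(r^{s''-s'}-1)\le r^{2L}$ would contradict Lemma 4.1, applied with $2L$. So the proportion of close $s'$ is at most $1/L+O(L/k^l)$. Summed over $i\in I$, this is $o(1)$.

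Every $i\le n$ satisfies $i\le i^*\le2i+\lceil\sqrt n\rceil$ for some $i^*\in I$, and $\|\Delta^iz\|\ge\Delta^{-i^*}\|\Delta^{i^*}z\|$. This proves the claim.

*Step 2: a bound at every scale.* Fix $\kappa$ as in Lemma 4.2 with $\kappa C_1\le\beta/2$, together with the corresponding $n_0$ and $K_1$. Let $\nu_m\to\nu$ along a subsequence. Write $m=l+n$, where $2\log_km\le l\le2\log_km+n_0$ and $n_0\mid n$. By (3.3), $\mathcal P^n\nu_l\to\nu$.

For pairs satisfying (4.2) we have $\Phi_n(z(s,s'))=e^{O(\sqrt n)}$. By Lemma 4.2 and Markov's inequality, for each fixed $\delta>0$ and independent uniform $s,s'$,
$$\mathbb P\big(\|z(s,s')\Pi_n\|\le2\delta\big)\le K_1(2\delta)^\kappa+o(1).\tag{4.3}$$

Let $W$ be a union of $J$ open balls of radius $\delta$. Partition it into at most $J$ sets of diameter at most $2\delta$. The Cauchy–Schwarz inequality, applied first to these sets and then to the choice of $\Pi_n$, bounds $\mathcal P^n\nu_l(W)^2$ by $J$ times the probability in (4.3). Since $W$ is open,
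$$\nu(W)^2\le JK_1(2\delta)^\kappa.\tag{4.4}$$

*Step 3: entropy.* If an $R$-invariant probability measure has entropy zero, then its Shannon entropy on the $r$-adic cubes of side $r^{-L}$ is $o(L)$. By Markov's inequality, at least half of its mass lies on $r^{o(L)}$ such cubes. By (4.4), their $\nu$-measure tends to zero. So the measure is not bounded by a multiple of $\nu$. ∎

## 5. Equidistribution in the $r$-adic integers

Consider $N$ admissible families of pairwise different dimensions $d_1,\dots,d_N$. In this section and the next, $A_a$ denotes their block diagonal sum, of size $D=\sum d_i$. A vector is *full* if each of its $N$ blocks is nonzero.

Let $\Theta=\mathbb Z[1/r]^D/\mathbb Z^D$. We write $\theta\to\infty$ when $\theta$ leaves every finite subset of $\Theta$.

**Proposition 5.1.** *There is a sequence $n_i\to\infty$ such that, for every full $v\in\mathbb Z^D$, the limit*
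$$\psi_v(\theta)=\lim_{i\to\infty}\mathbb E\,e(\theta\,\Pi_{n_i}v)$$
*exists for all $\theta\in\Theta$, and $\psi_v(\theta)\to0$ as $\theta\to\infty$.*

We need two standard facts about compact semigroups. First, the limit points of the powers of an element form an abelian group. The second is the following structure theorem.

**Theorem 5.2** (Pym [Py]; see [HM, Chapter 2]). *Let $\eta=\eta*\eta$ be a probability measure on a compact metrizable semigroup, with support $\Sigma$. Then $\Sigma$ is a semigroup containing an idempotent $\iota$, and $G=\iota\Sigma\iota$ is a compact group with identity $\iota$. Moreover, $\eta$ is the law of a product $XgY$ of independent random elements of $\Sigma$, where $g$ is distributed according to the Haar measure of $G$.*

*Proof of Proposition 5.1.* Put $\mathbb Z_r=\prod_{p\mid r}\mathbb Z_p$, and let $\mu$ be the law of $\Pi_1$ on the compact semigroup of block diagonal matrices over $\mathbb Z_r$. The limit points of $\mu^{*n}$ form a group under convolution. Let $\eta=\lim\mu^{*n_i}$ be its identity.

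The function $A\mapsto e(\theta Av)$ extends to a locally constant function of matrices over $\mathbb Z_r$. Therefore
$$\psi_v(\theta)=\int e(\theta Av)\,d\eta(A).$$
Take $\Sigma$, $\iota$, $G$, $X$, $g$, $Y$ from Theorem 5.2. For $p\mid r$, let $W_p=\iota\,\mathbb Q_p^D$ be the image of $\iota$ acting on columns, and let $G_p\subset GL(W_p)$ be the image of $G$.

*Step 1: if $w\in W_p$ is full, then $G_pw$ is not contained in a finite union of affine hyperplanes of $W_p$.*

Let $\zeta$ be the inverse of $\mu*\eta$ in the group of limit points. Then $\zeta=\eta*\zeta*\eta$, so the support of $\zeta$ contains an element $\gamma=\iota\gamma\iota$. Since $\eta=\eta*\mu^{*n}*\zeta^{*n}$, we have
$$\iota A\gamma^n\in G\qquad\text{for every product $A$ of length }n\ge1.\tag{5.1}$$
In particular, $\gamma$ is invertible on $W_p$.

Work over an algebraic closure of $\mathbb Q_p$. The pairs $(A,\gamma^n)$ in (5.1) form a subsemigroup of $GL_D\times GL(W_p)$, so their Zariski closure $\hat H$ is a group. It projects onto the Zariski closure $H$ of the products $A$, and its second projection is commutative. Hence $\hat H$ contains $H'\times\{1\}$, where $H'=[H^\circ,H^\circ]$.

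Suppose that $G_pw$ lies in a finite union of affine hyperplanes. By (5.1) and Zariski density, so does $\iota H'w$. As $H'$ is connected, $\iota H'w$ lies in a single affine hyperplane.

On the other hand, the $N$ blocks are nontrivial irreducible $H'$-modules, pairwise non-isomorphic because their dimensions differ. The span of the vectors $hw-w$, $h\in H'$, is a submodule. The image of $w$ in the quotient is fixed by $H'$ and hence is zero. So this submodule contains the full vector $w$, and must be the whole space. Thus $\iota H'w$ affinely spans $W_p$, a contradiction.

*Step 2: if $w\in\iota\mathbb Z_r^D$ is full at every prime $p\mid r$, then the Fourier transform of the law of $gw$ vanishes at infinity on the dual of $\iota\mathbb Z_r^D$.*

The subgroup $U=\{g\in G:g\equiv\iota\bmod r\}$ has finite index. It is a closed subgroup of a product of pro-$p$ groups for distinct primes, so it is the product of its projections $U_p$. Splitting $G$ into cosets of $U$, we see that it suffices to treat, for each $p$, the law $\lambda$ of $gw_p$ with $g$ distributed according to the Haar measure of $U_p$.

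The group $U_p$ is a compact $p$-adic Lie group, open in $G_p$. The analytic map $\varphi(g)=gw_p$ sends no nonempty open set into an affine hyperplane, since otherwise finitely many translates of that hyperplane would cover $G_pw_p$. Hence, on every small ball, the images of the differentials of $\varphi$ span $W_p$.

Let $m=\dim W_p$. On any product of $m$ small balls, some $m\times m$ minor of the differential of
$$(g_1,\dots,g_m)\mapsto\varphi(g_1)+\dots+\varphi(g_m)$$
is therefore a nonzero power series. Its zero set is null, so this map is a submersion almost everywhere. It follows that $\lambda^{*m}$ is absolutely continuous. By the Riemann–Lebesgue lemma, $\hat\lambda^m$ vanishes at infinity, and so does $\hat\lambda$.

*Step 3: conclusion.* The bounds of Lemma 2.4 pass to $\eta$, because the events involved are clopen. We apply them block by block.

First, $XgYv$ is almost surely full at every $p\mid r$. Since $g=g\iota$, the same is true of $w=\iota Yv$.

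Second, let $\theta\to\infty$. Then $\max_{p\mid r}|\theta|_p\to\infty$, so $\max_{p\mid r}|\theta XgY|_p\to\infty$ in probability. Since $|\theta X\iota|_p\ge|\theta XgY|_p$, the order of the character $w'\mapsto e(\theta Xw')$ of $\iota\mathbb Z_r^D$ tends to infinity in probability.

Now write $\psi_v(\theta)=\mathbb E\,e(\theta Xgw)$ and integrate first over $g$. By Step 2, for almost every fixed $Y$ this inner integral tends to zero in probability with respect to $X$. Bounded convergence finishes the proof. ∎

## 6. Proof of the normality criterion

We keep the notation of Section 5.

**Theorem 6.1.** *Let $(\nu^{(n)})$ be a backward orbit of probability measures on $\mathbb T^D$. Assume that every $R$-invariant probability measure bounded by a multiple of $\nu^{(0)}$ has positive entropy. Then $\widehat{\nu^{(0)}}(v)=0$ for every full $v\in\mathbb Z^D$.*

Fix a full $v$. Call a backward orbit $(\sigma^{(n)})$ *null* if $\widehat{\sigma^{(0)}}(v)=0$. Inequalities between backward orbits are understood termwise. The proof rests on the following lemma.

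**Lemma 6.2.** *Let $(\rho^{(n)})$ be a backward orbit of probability measures with $h(\rho^{(0)})>0$. Then there is a nonzero null backward orbit $\sigma\le\rho$.*

*Proof.* Put $h=h(\rho^{(0)})$. Entropy is affine and does not increase under factor maps, so $h(\rho^{(n)})\ge h$ for all $n$.

Fix an integer $t\ge4/h$. Disintegrate $\rho^{(n)}$ over the map $R^t$, and let $\rho_z$ be the conditional measure on the fiber $R^{-t}z$, which has $r^{tD}$ points. The partition into cubes of side $1/r$ is a one-sided generator. Hence the information function
$$I(y)=-\log\rho_{R^ty}(\{y\})$$
has mean $t\,h(\rho^{(n)})\ge th$. Also $\rho^{(n)}\{I>tD\log r+a\}\le e^{-a}$ for all $a\ge0$.

Let $\tilde\rho_{n,t}$ be the restriction of $\rho^{(n)}$ to the set $\{I\ge th/2\}$, and let $m_{n,t}$ be its mass. The preceding bounds give
$$th\le \tfrac12th+m_{n,t}\,tD\log r+1,\qquad\text{so}\qquad m_{n,t}\ge c:=\frac{h}{4D\log r}.$$
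The corresponding restrictions $\tilde\rho_z$ of the $\rho_z$ have mass at most 1, and all their atoms have mass at most $e^{-th/2}$.

Let $v'$ be any full integer vector. By the Cauchy–Schwarz inequality,
$$\begin{aligned}\big|\widehat{\mathcal P^n\tilde\rho_{n,t}}(v')\big|^2&\le\int\mathbb E\,\Big|\sum_{y}\tilde\rho_z(y)\,e(y\Pi_nv')\Big|^2d\rho^{(n)}(z)\\&=\int\sum_{y,y'}\tilde\rho_z(y)\tilde\rho_z(y')\,\mathbb E\,e\big((y-y')\Pi_nv'\big)\,d\rho^{(n)}(z).\end{aligned}$$
The differences $y-y'$ lie in the finite set $r^{-t}\mathbb Z^D/\mathbb Z^D\subset\Theta$. Along the sequence of Proposition 5.1 we therefore have, for every finite $F\subset\Theta$,
$$\limsup_{i\to\infty}\big|\widehat{\mathcal P^{n_i}\tilde\rho_{n_i,t}}(v')\big|^2\le|F|\,e^{-th/2}+\sup_{\theta\notin F}|\psi_{v'}(\theta)|.\tag{6.1}$$

By a diagonal argument, take subsequential limits, first as $i\to\infty$ and then as $t\to\infty$, to define
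$$\tilde\sigma^{(m)}=\lim_t\lim_i\mathcal P^{n_i-m}\tilde\rho_{n_i,t}\qquad(m\ge0).$$
These measures have mass at least $c$, and satisfy $\tilde\sigma^{(m)}\le\rho^{(m)}$ and $\tilde\sigma^{(m)}=\mathcal P\tilde\sigma^{(m+1)}$. By (6.1) and Proposition 5.1, the Fourier coefficients of $\tilde\sigma^{(0)}$ vanish at all full vectors, in particular at $r^jv$ for every $j\ge0$.

Finally, let $\sigma^{(m)}$ be the limit of $\frac1T\sum_{j<T}R^j_*\tilde\sigma^{(m)}$ along a subsequence common to all $m$. Since $R$ commutes with $\mathcal P$ and preserves $\rho^{(m)}$, this is a null backward orbit of mass at least $c$, bounded by $\rho$. ∎

*Proof of Theorem 6.1.* The null backward orbits bounded by $(\nu^{(n)})$ form a nonempty compact set in the product of the weak* topologies. Choose one, $\sigma$, of maximal mass. If $\sigma\ne\nu$, then $\nu-\sigma$ can be normalized to a backward orbit satisfying the hypothesis of Lemma 6.2. That lemma gives a nonzero null backward orbit bounded by $\nu-\sigma$. Adding it to $\sigma$ contradicts maximality. Hence $\nu$ is null. ∎

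*Proof of Theorem 1.3.* By Weyl's criterion, we must show that
$$\frac1T\sum_{n<T}e(r^nx)\to0\qquad\text{for }x=\sum_ih_ix_i,$$
where the integers $h_i$ are not all zero. After discarding some of the sequences, we may assume that all $h_i$ are nonzero.

The sequence $\sum h_ic_i$ has a representation (1.1) with block diagonal matrices, $u=(u_1,\dots,u_N)$ and $V(M)=(h_iV_i(M))_{i\le N}$. Since $x_i\neq0$, we have $V_i(0)\ne0$. By (A1), every $V(M)$ is full.

Let $\nu^{(0)}$ be a limit point of the associated measures $\nu_m$. By Lemma 3.4 it begins a backward orbit. Its projection to the first block is a limit point of the measures associated with $c_1$. By Proposition 4.3, every invariant probability measure bounded by a multiple of $\nu^{(0)}$ has a factor of positive entropy. Theorem 6.1 now gives $\widehat{\nu^{(0)}}(V(M))=0$ for all $M$.

This holds for every limit point, so $\hat\nu_m(V(M))\to0$. Lemma 3.2 completes the proof. ∎

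## 7. The Thue–Morse constant and Stern's sequence

### 7.1. Powers of the Thue–Morse product

Let
$$F(z)=\prod_{j\ge0}\big(1-z^{2^j}\big)=\sum_{n\ge0}(-1)^{t_n}z^n,\qquad F(z)^d=\sum_{n\ge0}c_d(n)z^n.$$
Arithmetic properties of the sequences $c_d$ were studied by Gawron, Miska and Ulas [GMU].

**Proposition 7.1.** *For every $d\ge2$, the sequence $c_d$ is 2-regular and admissible of rank $d$.*

*Proof.* Put $c_d(n)=0$ for $n<0$. The identity $F(z)^d=(1-z)^dF(z^2)^d$ gives
$$c_d(n)=(-1)^n\sum_j\binom d{n-2j}c_d(j).$$
So (1.1) holds with $V(n)=(c_d(n-i))_{0\le i<d}$, $u=(1,0,\dots,0)$ and
$$A_a=(-1)^aJB_a,\qquad B_a=\left(\binom d{2j+a-i}\right)_{0\le i,j<d},\qquad J=\operatorname{diag}\big((-1)^i\big)_{0\le i<d}.$$

Identify a polynomial $g$ of degree less than $d$ with the column $(g(-i))_{0\le i<d}$. Define
$$(Eg)(X)=g(X+1),\qquad(Sg)(X)=\frac12\sum_{l=0}^d\binom dl\,g\Big(\frac{X-l}2\Big).$$
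The $d$-th difference of $g$ vanishes, so the even and the odd values of $l$ contribute equally to $Sg$. Thus $(Sg)(n)=\sum_j\binom d{n-2j}g(j)$ for every integer $n$. This shows that
$$B_0=S,\qquad B_1=ES.$$
We also have $SE=E^2S$.

*Conditions (A1) and (A3).* In the monomial basis, both $S$ and $ES$ are triangular with diagonal entries $2^{d-1},\dots,2,1$. So $|\det A_a|$ is a power of 2. This gives (A1), and (A3) for odd primes. Every product of the $B_a$ has the eigenvalue 1, so it is not twice an integer matrix. Since $A_a\equiv B_a\pmod2$, condition (A3) also holds for the prime 2.

*Condition (A2).* We have
$$(A_0^{-1}A_1)^2=S^{-1}E^2S=E,\qquad(A_1A_0^{-1})^2=JE^2J.$$
These matrices are unipotent, so they belong to the identity component $H^\circ$ of the Zariski closure.

Each of $E$ and $E^2$ is a single Jordan block, whose invariant subspaces are the spaces $Q_j$ of polynomials of degree less than $j$. A proper nonzero $H^\circ$-invariant subspace would therefore satisfy $Q_j=JQ_j$ for some $0<j<d$. Then the column $((-1)^i)_{0\le i<d}$ would represent a polynomial of degree at most $d-2$. This is impossible, because its $(d-1)$-st difference is $\pm2^{d-1}$. Hence $H^\circ$ is irreducible. ∎

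*Proof of Theorem 1.1.* Put $y=F(1/r)$. Since $(-1)^{t_n}=1-2t_n$,
$$y=\frac r{r-1}-2r\tau_r.$$
The Thue–Morse sequence has linear block complexity, so $\tau_r$ is deterministic. By Theorem 2.1, so is every element of $\mathbb Q+\mathbb Q\tau_r=\mathbb Q+\mathbb Qy$. This settles the case $\deg P\le1$.

Let $\deg P=m\ge2$, and write
$$P(\tau_r)=(q_0+q_1y)+(q_2y^2+\dots+q_my^m),\qquad q_i\in\mathbb Q,\quad q_m\ne0.$$
Mahler [Mah] proved that $y$ is transcendental, so its powers are irrational. By Proposition 7.1 and Theorem 1.3, the sequence $(r^ny^2,\dots,r^ny^m)_{n\ge0}$ is uniformly distributed modulo 1. Thus every nontrivial integer combination of $y^2,\dots,y^m$ is normal.

The second bracket is a nonzero rational multiple of such a combination, and the first is deterministic. By Theorem 2.1, their sum is normal. ∎

### 7.2. Stern's sequence

Stern's diatomic sequence is defined by $s(0)=0$, $s(1)=1$, $s(2n)=s(n)$ and $s(2n+1)=s(n)+s(n+1)$.

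**Corollary 7.2.** *For every $r\ge2$, the number $\sum_{n\ge0}s(n)r^{-n}$ is normal in base $r$.*

*Proof.* The columns $V(n)=(s(n),s(n+1))^{\mathsf T}$ satisfy (1.1) with
$$A_0=\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad A_1=\begin{pmatrix}1&1\\0&1\end{pmatrix}.$$
These matrices generate $SL_2(\mathbb Z)$, so they form an admissible family. The number is transcendental [Co], and Theorem 1.3 applies. ∎

**Remark 7.3.** We have
$$\sum_{n\ge0} s(n+1)z^n=\prod_{j\ge0}\big(1+z^{2^j}+z^{2^{j+1}}\big)=\frac{F(z^3)}{F(z)}.$$
Thus $F(r^{-3})/F(r^{-1})$ is a normal quotient of two deterministic numbers, both defined by the Thue–Morse sequence.

### 7.3. Open problems

Our argument gives normality only in the base at which the series is evaluated, and it gives no rate of convergence. We end with three questions that it leaves open.

1. Is $1/\tau_2$ normal in base 2? This would be a classical example of a normal number with a deterministic reciprocal, as asked for in [BD]. The coefficients of $1/F$ grow faster than every polynomial, so they do not form a regular sequence.
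2. Does Theorem 1.3 hold without (A3), or for singular matrices under a suitable condition on the ranks of their products?
3. Is $\prod_{j\ge0}(1+3\cdot2^{-2^j})$ normal in base 2? Here $d=1$ and the matrices are the scalars 1 and 3, so the question is related to Furstenberg's $\times2,\times3$ problem.
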